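\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage,booktabs}
\usepackage[noabbrev,capitalise]{cleveref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}{Claim}[thm]

\newcommand{\eps}{\varepsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}

\begin{document}
\title{A two-sided book algorithm for diagonal Ramsey numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gupta, Ndiaye, Norin and Wei proved that $R(k,k)\le 3.8^{k+o(k)}$. A sequence of
improvements has since lowered the base to $3.4451$, the last being due to Chen,
Fan and Wang. We show that
$$R(k,k)\le 3.18^k$$
for all sufficiently large $k$. The proof grows a red book and a blue book at the
same time, with weighted pages. It controls the two relevant densities by a new,
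nearly sharp correlation inequality for a pair of positive semidefinite kernels.
The numerical part consists of two short tables.
\end{abstract}
\maketitle

\section{Introduction}

The \emph{Ramsey number} $R(k,\ell)$ is the least $N$ for which each coloring of
the edges of $K_N$ in red and blue produces a red $K_k$ or a blue $K_\ell$. It is
finite by Ramsey's theorem~\cite{R30}. The classical estimates of
Erd\H{o}s~\cite{E47} and of Erd\H{o}s and Szekeres~\cite{ES35} place $R(k,k)$
between $2^{k/2}$ and $4^k$.

Thomason~\cite{T88}, Conlon~\cite{C09} and Sah~\cite{S23} gained subexponential
factors in the upper bound. Campos, Griffiths, Morris and
Sahasrabudhe~\cite{CGMS} were the first to lower its base, using their \emph{book
algorithm}. Gupta, Ndiaye, Norin and Wei~\cite[Theorem 1]{GNNW} recast this
algorithm as an induction and proved that, uniformly for $1\le\ell\le k$,
\begin{equation}\label{e:GNNW}
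R(k,\ell)\le e^{G(\ell/k)k+o(k)}\binom{k+\ell}{\ell},\qquad
G(\lambda)=(-0.25\lambda+0.03\lambda^2+0.08\lambda^3)e^{-\lambda}.
\end{equation}
On the diagonal this gives the base $3.7992\ldots$. Lu and Wang~\cite{LW} reduced
it to $3.69507$. The bases $3.4986\ldots$ (Zhao, Booth-Clibborn and Schwahn),
$3.4913\ldots$ and $3.4826\ldots$ were reported next; see~\cite{CFW} for
references. The best bound known to us is
\begin{equation}\label{e:CFW}
R(k,k)\le 3.4451^k \qquad\text{for large } k,
\end{equation}
which has a computer-assisted proof by Chen, Fan and Wang~\cite{CFW}.

The arguments of \cite{CGMS,GNNW,LW,CFW} work with a reservoir $X$, from which
clique vertices are taken, and one set $Y$ of \emph{pages}, densely joined to $X$
in red. Only the red clique found in $X$ is extended into $Y$. Balister et
al.~\cite{BBC} instead keep a page set for every color. They control all the
densities at once through the observation that the mixed moments of positive
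semidefinite kernels are non-negative. Their geometric lemma has been refined for
many colors~\cite{NT,YM}, but this line of work has not given competitive
constants for two colors.

We make the symmetric approach efficient. From~\cite{BBC} we take the two page
sets and the positivity of moments. From~\cite{GNNW} we take the use of a high
power of the excess density, the descent through neighborhoods, and the reuse of
improved bounds. Unequal exponents for the sizes of the sets were used
in~\cite{LW}. Vertex weights, which allow a page set to be tilted towards a
neighborhood rather than restricted to it, appear in a dual form in~\cite{CFW}.
The case of one page set in our \cref{t:book} is essentially a version of their
result.

\vskip 5pt
In \cref{s:corr} we prove the first new ingredient. Up to a truncation, it says
that random variables $s,t$ with non-negative mixed moments satisfy
\begin{equation}\label{e:corrintro}
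\bb{E}\min\{e^{s+2t/5},e^{2s/5+t}\}\ge 0.9 .
\end{equation}
The constant cannot be replaced by $0.902$.

\vskip 5pt
In \cref{s:book} we turn \eqref{e:corrintro} into a book theorem. The second new
ingredient is a way of doing so with no loss in the exponent: we make a long block
of steps with weighted sets, measured by entropy, and only then return to
ordinary sets. Together with the Erd\H{o}s--Szekeres bound and one numerical
evaluation, this already gives the base $3.394$ (\cref{c:easy}). In \cref{s:opt}
we feed better off-diagonal bounds into the book theorem and obtain our main
result.

\begin{thm}\label{t:main}
There is an absolute constant $C$ such that
$$R(k,\ell)\le Ce^{0.578(k+\ell)}$$
for all positive integers $k$ and $\ell$.
\end{thm}

As $e^{1.156}=3.177\ldots$, we have $R(k,k)\le 3.18^k$ for large $k$, improving
\eqref{e:CFW}. We also obtain the following bound for the whole range. The
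corresponding consequence of \eqref{e:GNNW} has $\ell/20$ in place of $\ell/6$.

\begin{cor}\label{c:range}
Uniformly for $1\le \ell\le k$, we have
$R(k,\ell)\le e^{-\ell/6+o(k)}\binom{k+\ell}{\ell}$.
\end{cor}

The proof of \cref{t:main} is self-contained. The bound \eqref{e:GNNW} is used
only for the range $\ell\le 0.3k$ of \cref{c:range}.

\subsection{Notation}
Logarithms are natural. A \emph{coloring} is a red-blue edge coloring of the
complete graph on a finite non-empty set $V$. Red is color $1$ and blue is color
$2$. We write $N_i(v)$ for the set of vertices joined to $v$ in color $i$, so
$v\notin N_i(v)$. For non-empty $W\subseteq V$, let $\omega_i(W)$ be the largest
order of a clique of color $i$ in $W$, and let $d_i(v,W)=|N_i(v)\cap W|/|W|$. The
entropy of a probability measure $\eta$ on $V$ is
$H(\eta)=-\sum_y\eta(y)\log\eta(y)$.

\section{A correlation inequality}\label{s:corr}

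We bound the function in \eqref{e:corrintro} from below by a power series with
non-negative coefficients. Its constant term is $1.1e^{-1/5}=0.9006\ldots$.

\begin{lem}\label{l:pointwise}
For all real $s$ and $t$,
$$\min\{e^{s+2t/5},e^{2s/5+t}\}\ge
e^{-1/5}\left(1.1+0.72(s+t)+0.9\,st\,e^{(s+t)/5}\right).$$
\end{lem}

\begin{proof}
Put $w=s+t$ and $y=0.3|s-t|$. The left side equals $e^{0.7w-y}$, and
$0.9st=0.225w^2-2.5y^2$. So we must show that
$$e^{w/5}\left(e^{1/5+w/2-y}+2.5y^2-0.225w^2\right)\ge 1.1+0.72w .$$
The left side is convex in $y$. It is minimized at the unique $z=z(w)>0$ with
$5z=e^{1/5+w/2-z}$, where it equals
$$Q(w)=e^{w/5}\left(F(w)-0.225w^2\right),\qquad F=5z+2.5z^2 .$$
Let $u=z/(1+z)$. Differentiating with respect to $w$ gives
$$z'=u/2,\qquad u'=u(1-u)^2/2,\qquad F'=2.5z,\qquad F''=1.25u .$$
As $z(0)=1/5$, we have $Q(0)=1.1$ and $Q'(0)=0.72$. For $w\le-6$,
$$Q(w)\ge-0.225w^2e^{w/5}\ge-22.5e^{-2}>-3.1>1.1+0.72w.$$
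It therefore suffices to show that $Q$ is convex on $[-6,\infty)$.

We have $Q''=e^{w/5}\psi$, where
$$\psi(w)=1.2z+0.1z^2+1.25u-(0.009w^2+0.18w+0.45).$$
The quadratic in parentheses is negative on $[-6,-3]$, so $\psi>0$ there. Let
$w\ge-3$. Since $w=2(\log(5z)+z-1/5)$, we have $z\ge1/20$ and $u\ge1/21$. Further,
$\psi''=\phi(u)-0.018$, where
$$\phi(u)=u\left(0.05+0.25(1-u)^2+0.3125(1-u)^3(1-3u)\right).$$
If $1/21\le u\le1/5$, then $(1-u)^2\ge1-2u$ and $(1-u)^3(1-3u)\ge1-6u$ give
$$\phi(u)\ge u(0.6125-2.375u)\ge0.023.$$
If $u\ge1/5$, then $(1-u)(1-3u)\ge-1/3$ gives $\phi(u)\ge0.05u+0.14u(1-u)^2$.
This is at least $0.025$, because $u(1-u)^2\ge1/8$ on $[1/5,1/2]$. Thus
$\psi''\ge0.005$ on $[-3,\infty)$. Finally $\psi(0)=0.00233\ldots$ and
$\psi'(0)=-0.00432\ldots$, so on this interval
$$\psi(w)\ge0.00233-0.00433|w|+0.0025w^2>0 .\qedhere$$
\end{proof}

In the application we can only use bounded values of $s$ and $t$. The next lemma
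shows that a weak bound on the upper tails is enough to discard the others.

\begin{lem}\label{l:trunc}
Let $c_0,c_1,c_2\ge0$, let $\sigma>0$, let $D$ be a positive integer, and put
\begin{equation}\label{e:P}
P(s,t)=c_0+c_1(s+t)+c_2\,st\,e^{(s+t)/5}.
\end{equation}
Let $n$ be sufficiently large in terms of these parameters, and let $r$ be
sufficiently large in terms of $n$. Suppose that random variables $s,t$ take
finitely many values and satisfy
\begin{enumerate}
\item $\bb{E}[s^it^j]\ge0$ for all integers $i,j\ge0$, and
\item $\max\{\bb{P}(s\ge x),\bb{P}(t\ge x)\}\le n^D(1+0.8x/r)^{-r}$ for all $x\ge0$.
\end{enumerate}
Then $\bb{E}\left[P(s,t)\mathbf 1_{\{|s|,|t|\le n\}}\right]\ge c_0-\sigma$.
\end{lem}

\begin{proof}
Let $U=\max\{|s|,|t|\}$. Let $P_J$ be obtained from $P$ by replacing the
exponential with its Taylor polynomial of degree $J$. Choose $J=J(n)$ so that
$|P-P_J|\le\sigma/2$ when $U\le n$. By (1), $\bb{E}P_J\ge c_0$. It remains to show
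that $\bb{E}[|P_J|\mathbf 1_{\{U>n\}}]\le\sigma/2$.

Write $s_+=\max\{s,0\}$. By (2), for a fixed $d\ge1$,
$$\bb{E}s_+^d\le n^D\int_0^\infty d\,x^{d-1}(1+0.8x/r)^{-r}\,\mathrm{d}x,$$
and the right side tends to $n^Dd!(5/4)^d$ as $r\to\infty$. We may thus assume
that $\bb{E}s_+^d\le2n^Dd!(5/4)^d$ for $d\le J+D+4$, and likewise for $t$. For odd
$d$, (1) gives $\bb{E}|s|^d\le2\bb{E}s_+^d$, and likewise for $t$. For even $d$ we
use $U^d\le1+U^{d+1}$. Hence
$$\bb{E}U^d\le11n^D(d+1)!(5/4)^d\qquad\text{for } d\le J+D+3 .$$
Since $\mathbf 1_{\{U>n\}}\le(U/n)^{D+1}$, we obtain
\begin{align*}
\bb{E}[|P_J|\mathbf 1_{\{U>n\}}]
&\le n^{-D-1}\,\bb{E}\Big[U^{D+1}\Big(c_0+2c_1U+c_2U^2\sum_{j\le J}\frac{(2U/5)^j}{j!}\Big)\Big]\\
&\le\frac Cn\sum_{j\ge0}\frac{(j+D+4)!}{j!\,2^j},
\end{align*}
where $C$ depends only on $c_0,c_1,c_2$ and $D$. The series converges, so this is
at most $\sigma/2$ for large $n$.
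\end{proof}

\section{The book algorithm with two page sets}\label{s:book}

For $0<p\le1$ and $0\le\theta\le1$ let
$$I(p,\theta)=(p+\theta(1-p))\log\frac{p+\theta(1-p)}{p}+(1-\theta)(1-p)\log(1-\theta),$$
with $0\log0=0$. This is the cost of tilting a measure towards a set: if
$\eta(N)=p$ and $\eta'=(1-\theta)\eta+\theta\,\eta(\cdot\mid N)$, then
\begin{equation}\label{e:KL}
\sum_y\eta'(y)\log\frac{\eta'(y)}{\eta(y)}=I(p,\theta).
\end{equation}
The function $I$ is continuous and $I(p,1)=\log(1/p)$. It is convex in $p$, by the
joint convexity of relative entropy. Being non-negative and zero at $p=1$, it is
also non-increasing in $p$.

A \emph{system} consists of a number $m\in\{1,2\}$ of page sets, a tilt
$0<\theta<1$, gains $g_1,g_2>0$, and, for each $i\le m$, an exponent $a_i>0$ and a
density $0<p_i<1$. Put $\theta_{ij}=1$ if $i=j$ and $\theta_{ij}=\theta$
otherwise. In a step of color $j$ the $i$-th page set will be tilted by
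$\theta_{ij}$, so we define
$$M_j=\exp\Big(-g_j+\sum_{i\le m}a_iI(p_i,\theta_{ij})\Big)\qquad(j=1,2).$$
The system is \emph{feasible} if there are $\pi_1,\pi_2>0$ and a function $P$ as
in \eqref{e:P}, with $c_0,c_1,c_2\ge0$, such that $\pi_1M_1+\pi_2M_2<c_0$ and
\begin{equation}\label{e:minorant}
\min\{\pi_1e^{s+\theta t},\pi_2e^{\theta s+t}\}\ge P(s,t).
\end{equation}
Here \eqref{e:minorant} is required for all real $s,t$ if $m=2$, and for all real
$s$ with $t=0$ if $m=1$.

\begin{obs}\label{o:feasible}
A system is feasible in each of the following cases.
\begin{enumerate}
\item $m=2$, $\theta=2/5$ and $M_1+M_2<0.9$.
\item $m=1$, $\theta=3/4$ and, for some $0<\mu<1$,
$$g_1+a_1\log p_1\ge\log\frac1{1-\mu}+\frac\mu3,\qquad
g_2>\log\frac1\mu-\frac{1-\mu}4+a_1I(p_1,3/4).$$
\end{enumerate}
\end{obs}

\begin{proof}
For (1), take $\pi_1=\pi_2=1$ and use \cref{l:pointwise}. For (2), take
$c_0=1+\mu/3$, $P(s,0)=c_0+s$, $\pi_1=e^{c_0-1}$ and
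$\pi_2=\theta^{-1}e^{\theta c_0-1}$. Then \eqref{e:minorant} follows from
$e^{y-1}\ge y$, and the hypotheses say that $\pi_1M_1\le1-\mu$ and
$\pi_2M_2<4\mu/3$.
\end{proof}

Fix a system and a coloring. Adapting a term from~\cite{GNNW}, we call a tuple
$(X,Y_1,\dots,Y_m)$ of non-empty vertex sets a \emph{candidate} if
$$\eps_i=\min_{u\in X}d_i(u,Y_i)-p_i>0\qquad\text{for every } i\le m.$$
The sets need not be disjoint. The \emph{$r$-potential} of a candidate is
$$\log|X|+\sum_{i\le m}\left(a_i\log|Y_i|+r\log\eps_i\right)
-g_1\omega_1(X\cup Y_1)-g_2\omega_2(X\cup Y_2),$$
where $Y_2=\emptyset$ if $m=1$. The following lemma is the core of the paper.

\begin{lem}\label{l:bookmain}
For every feasible system there is $r>0$ such that, in every coloring, every
candidate of maximum $r$-potential satisfies $|X|<r$.
\end{lem}

\begin{proof}
We first describe the plan. Starting from a maximizing candidate with $|X|\ge r$,
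we make $n$ steps.
\begin{itemize}
\item In each step we pick a vertex $v$ of the reservoir and a color $j$. We
restrict the reservoir and the page set of color $j$ to $N_j(v)$. The other page
set is only tilted towards the neighborhood of $v$ in its own color.
\item The changes in degrees are positive semidefinite kernels. By
\cref{l:trunc}, some step increases a weighted version of the potential by a
constant.
\item Passing from weighted sets back to a candidate costs only $O(\log n)$. For
large $n$ this contradicts maximality.
\end{itemize}

Fix $\pi_1,\pi_2$ and $P$ as in the definition of feasibility, and choose
$\sigma>0$ with
\begin{equation}\label{e:sigma}
c_0-2\sigma>e^{2\sigma}(\pi_1M_1+\pi_2M_2).
\end{equation}
We take $n$ large in terms of the system, and then $r$ large in terms of $n$.
Constants in $O(\cdot)$ depend only on the system, and those in $O_n(\cdot)$ may
also depend on $n$. We write $o(1)$ for a quantity that tends to zero as
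$r\to\infty$ with $n$ fixed, uniformly in all other choices.

Suppose that $(X,Y_1,\dots,Y_m)$ has maximum $r$-potential and $|X|\ge r$. Put
$$q_i=p_i+\eps_i,\qquad \kappa_i=1+\frac{\theta}{(1-\theta)q_i}=O(1).$$
A \emph{book of order $\nu\le n$} is a tuple
$\mc B=(S_1,S_2,Z,\eta_1,\dots,\eta_m)$ with the following properties.
\begin{itemize}
\item $Z\subseteq X$ is non-empty, and $\eta_i$ is a probability measure on $Y_i$.
\item $S_j\subseteq X$ is a clique of color $j$, and $|S_1|+|S_2|=\nu$. All of
$S_j$ is joined in color $j$ to all of $Z$ and, if $j\le m$, to all of the support
of $\eta_j$.
\item For some $b_i>0$, every non-zero value of $\eta_i$ has the form
$b_i\kappa_i^h$ with $h\in\{0,\dots,\nu\}$.
\end{itemize}
The non-empty sets $Y_i^h=\{y:\eta_i(y)=b_i\kappa_i^h\}$ are the \emph{levels} of
$\eta_i$. For $u\in Z$ define $f_i(u)$ by
$$\eta_i(N_i(u))-p_i=\eps_i\left(1+\frac{f_i(u)}r\right),$$
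and let $f=\sum_if_i$. Finally, set
\begin{align*}
\Gamma(\mc B)&=g_1|S_1|+g_2|S_2|-\log|X|+\sum_{i\le m}a_i\left(H(\eta_i)-\log|Y_i|\right),\\
\Phi(\mc B)&=\Gamma(\mc B)+\log\sum_{u\in Z}e^{f(u)}.
\end{align*}

\begin{claim}\label{c:flat}
Let $\mc B$ be a book and let $x_1,\dots,x_m>-r$. The set $U$ of all $u\in Z$ with
$f_i(u)\ge x_i$ for every $i$ satisfies
$$|U|\le n^{O(1)}e^{-\Gamma(\mc B)}\prod_{i\le m}(1+x_i/r)^{-r}.$$
\end{claim}

\begin{proof}
Assume that $U\neq\emptyset$, and let
$T_i=\sum_h\eta_i(Y_i^h)|Y_i^h|^{-a_i/r}$. For $u\in U$ we have
$$\sum_h\eta_i(Y_i^h)\left(d_i(u,Y_i^h)-p_i\right)\ge\eps_i(1+x_i/r),$$
so some level satisfies
$$d_i(u,Y_i^h)-p_i\ge\eps_i(1+x_i/r)\,|Y_i^h|^{-a_i/r}/T_i .$$
The same levels $Y_1',\dots,Y_m'$ work for all $u$ in some $U'\subseteq U$ with
$|U'|\ge|U|/(n+1)^m$. Then $(U',Y_1',\dots,Y_m')$ is a candidate. Any clique of
color $j$ in $U'\cup Y_j'$ can be extended by $S_j$, so
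$\omega_j(U'\cup Y_j')\le\omega_j(X\cup Y_j)-|S_j|$. (Here $Y_2'=\emptyset$ if
$m=1$.) Maximality now gives
$$\log|U'|+g_1|S_1|+g_2|S_2|+\sum_i\left(r\log(1+x_i/r)-r\log T_i\right)
\le\log|X|+\sum_ia_i\log|Y_i| .$$
It remains to prove that $r\log T_i\le-a_iH(\eta_i)+O(\log n)$.

Drop the index $i$. Let $w_h=\eta(Y^h)$ and $y_h=\log(\kappa^h/w_h)\ge0$, so that
$T=b^{a/r}\sum_hw_he^{ay_h/r}$. Since $w_h\le\kappa^ne^{-y_h}$, we have
$\sum_hw_hy_h^2e^{ay_h/r}=O_n(1)$ for $r\ge2a$. Using $e^y\le1+y+y^2e^y$ for
$y\ge0$, we get
$$r\log T\le a\log b+a\sum_hw_hy_h+o(1)=-aH(\eta)+a\sum_hw_h\log\frac1{w_h}+o(1).$$
The last sum is at most $\log(n+1)$.
\end{proof}

We will construct books $\mc B_0,\dots,\mc B_n$, where $\mc B_\nu$ has order
$\nu$ and
\begin{equation}\label{e:invariant}
\Phi(\mc B_\nu)\ge\sigma\nu-1,\qquad
|f_i(u)|\le3+2n\nu\quad\text{for all } u\in Z,\ i\le m.
\end{equation}
This gives a contradiction, as follows. Cover $[-3n^2,3n^2]^m$ by $n^{O(1)}$ unit
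cubes, and apply \cref{c:flat} to $\mc B_n$ at the lowest corner $(x_1,\dots,x_m)$
of each cube. As $(1+x_i/r)^{-r}=e^{-x_i+o(1)}$, we obtain
$\Phi(\mc B_n)\le O(\log n)$, which is less than $\sigma n-1$ for large $n$.

For $\mc B_0$, take $S_1=S_2=\emptyset$ and let $\eta_i$ be uniform on $Y_i$. Then
$f_i\ge0$ on $X$. By maximality, at most $(1+3/r)^{-r}|X|\le|X|/4$ vertices of $X$
have $f_i>3$. Let $Z$ consist of the vertices with $f_i\le3$ for all $i$. Then
$\Phi(\mc B_0)\ge-\log2$, as required.

Now let $\mc B=\mc B_\nu$ satisfy \eqref{e:invariant}, with $\nu<n$. Since
$|Z|\le|X|$ and $H(\eta_i)\le\log|Y_i|$, it follows from \eqref{e:invariant} that
\begin{equation}\label{e:large}
|Z|\ge e^{-O_n(1)}|X|,\qquad e^{H(\eta_i)}\ge e^{-O_n(1)}|Y_i|,\qquad
\eta_i(N_i(v))=q_i+o(1)\quad(v\in Z).
\end{equation}
For $v\in Z$ let $\eta_i^{v,1}=\eta_i(\cdot\mid N_i(v))$. Let $\eta_i^{v,\theta}$
be obtained from $\eta_i$ by multiplying the weights on $N_i(v)$ by $\kappa_i$ and
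normalizing. By \eqref{e:large} and the choice of $\kappa_i$, for
$\tau\in\{\theta,1\}$ we have
\begin{equation}\label{e:mix}
\eta_i^{v,\tau}=(1-\tau')\eta_i+\tau'\eta_i^{v,1}
\qquad\text{for some }\tau'=\tau+o(1)\text{ in }[0,1].
\end{equation}

\begin{claim}\label{c:entropy}
For all but $o(|X|)$ vertices $v\in Z$, for all $i\le m$ and $\tau\in\{\theta,1\}$,
\begin{equation}\label{e:entropy}
H(\eta_i^{v,\tau})\ge H(\eta_i)-I(p_i,\tau)-o(1).
\end{equation}
\end{claim}

\begin{proof}
Consider a level with $\eta_i(Y_i^h)\ge r^{-1/2}$. The support of $\eta_i$ has at
least $e^{H(\eta_i)}$ elements, so $b_i\le e^{-H(\eta_i)}$. By \eqref{e:large},
$|Y_i^h|\ge e^{-O_n(1)}r^{-1/2}|Y_i|$. Let $U$ be the set of $v\in X$ with
$d_i(v,Y_i^h)\ge q_i+r^{-1/2}$. If $U\ne\emptyset$, replacing $X$ by $U$ and $Y_i$
by $Y_i^h$ gives a candidate, so maximality implies
$$|U|\le|X|\left(|Y_i|/|Y_i^h|\right)^{a_i}(1+r^{-1/2})^{-r}=o(|X|).$$

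Let $v\in Z$ lie in none of these $O(n)$ sets $U$. Then
$\eta_i^{v,1}(Y_i^h)\le\eta_i(Y_i^h)+o(1)$ for every level, this being trivial for
levels of measure less than $r^{-1/2}$. By \eqref{e:mix} the same holds for
$\eta'=\eta_i^{v,\tau}$. Therefore
$$-\sum_y\eta'(y)\log\eta_i(y)=-\log b_i-\log\kappa_i\sum_hh\,\eta'(Y_i^h)
\ge H(\eta_i)-o(1).$$
By \eqref{e:KL}, the left side equals $H(\eta')+I(\eta_i(N_i(v)),\tau')$. The last
term is $I(q_i,\tau)+o(1)\le I(p_i,\tau)+o(1)$.
\end{proof}

Delete the exceptional vertices from $Z$. By \eqref{e:invariant} and
\eqref{e:large} this changes $\Phi$ by $o(1)$, and now \eqref{e:entropy} holds for
every $v\in Z$. Let $\xi$ be the probability measure on $Z$ proportional to $e^f$.
For $u,v\in Z$ put
$$K_i(v,u)=\frac r{\eps_iq_i}\Big(\eta_i(N_i(u)\cap N_i(v))
-\eta_i(N_i(u))\,\eta_i(N_i(v))\Big).$$
The matrix $K_i$ is a positive multiple of a covariance matrix, so it is positive
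semidefinite. By \eqref{e:large} and \eqref{e:mix},
\begin{equation}\label{e:shift}
\text{replacing }\eta_i\text{ by }\eta_i^{v,\tau}\text{ adds }
(\tau+o(1))K_i(v,u)\text{ to }f_i(u).
\end{equation}

\begin{claim}\label{c:tail}
For all $v\in Z$, $i\le m$ and $x\ge0$,
$$\xi\{u:K_i(v,u)\ge x\}\le n^{O(1)}(1+0.8x/r)^{-r}.$$
\end{claim}

\begin{proof}
Replacing $\eta_i$ by $\eta_i^{v,1}$ gives a book $\mc B'$, and
$\Gamma(\mc B')\ge\Gamma(\mc B)-O(1)$ by \eqref{e:entropy}. Suppose that
$K_i(v,u)\ge x$ and that $(f_1(u),\dots,f_m(u))$ lies in one of the unit cubes
above, with lowest corner $(x_1,\dots,x_m)$. By \eqref{e:shift}, the value of
$f_i(u)$ in $\mc B'$ is at least $x_i+0.9x$. Moreover,
$$1+\frac{x_i+0.9x}r\ge\Big(1+\frac{x_i}r\Big)\Big(1+\frac{0.8x}r\Big).$$
Apply \cref{c:flat} to $\mc B'$ and sum over the cubes. With $f$ computed in
$\mc B$, this gives
$$\sum_{u\in Z:\,K_i(v,u)\ge x}e^{f(u)}\le n^{O(1)}e^{-\Gamma(\mc B)}(1+0.8x/r)^{-r}.$$
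The claim follows, as
$\sum_{u\in Z}e^{f(u)}=e^{\Phi(\mc B)-\Gamma(\mc B)}\ge e^{-2-\Gamma(\mc B)}$.
\end{proof}

Choose $v$ and $u$ independently according to $\xi$. Let $s=K_1(v,u)$, and let
$t=K_2(v,u)$ if $m=2$ and $t=0$ if $m=1$. Entrywise products of positive
semidefinite matrices are positive semidefinite, so all mixed moments of $s$ and
$t$ are non-negative. By \cref{c:tail} we can apply \cref{l:trunc}, with $D$
depending only on the system. The event $u=v$ has probability $O_n(1/|X|)=o(1)$,
and $|P(s,t)|=O_n(1)$ when $|s|,|t|\le n$. Hence
\begin{equation}\label{e:offdiag}
\bb{E}\left[P(s,t)\mathbf 1_{\{|s|,|t|\le n,\ u\ne v\}}\right]\ge c_0-2\sigma .
\end{equation}
For $v\in Z$ and $j\in\{1,2\}$ define
\begin{align*}
Z_j(v)&=\{u\in Z\cap N_j(v):|K_i(v,u)|\le n\text{ for all }i\le m\},\\
E_j(v)&=\sum_{u\in Z_j(v)}\xi(u)\exp\Big(\sum_{i\le m}\theta_{ij}K_i(v,u)\Big).
\end{align*}
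Every pair $u\ne v$ is red or blue, so \eqref{e:minorant} and \eqref{e:offdiag}
give $\bb{E}[\pi_1E_1(v)+\pi_2E_2(v)]\ge c_0-2\sigma$. By \eqref{e:sigma} there
are $v$ and $j$ with $E_j(v)\ge e^{2\sigma}M_j$.

Add $v$ to $S_j$, replace $Z$ by $Z_j(v)$, and replace each $\eta_i$ by
$\eta_i^{v,\theta_{ij}}$. The result is a book $\mc B_{\nu+1}$ of order $\nu+1$.
By \eqref{e:shift}, each $f_i$ changes by at most $2n$ on $Z_j(v)$. By
\eqref{e:entropy} and \eqref{e:shift},
\begin{align*}
\Phi(\mc B_{\nu+1})-\Phi(\mc B_\nu)
&\ge g_j-\sum_{i\le m}a_iI(p_i,\theta_{ij})+\log E_j(v)-o(1)\\
&=\log\frac{E_j(v)}{M_j}-o(1)\ge\sigma .
\end{align*}
Thus \eqref{e:invariant} holds for $\mc B_{\nu+1}$, which completes the proof.
\end{proof}

We will use \cref{l:bookmain} in the following form.

\begin{thm}\label{t:book}
For every feasible system there are $\delta>0$ and $C$ with the following
property. Consider a coloring on $V$ and a non-empty set $X\subseteq V$ such that
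$d_i(v,V)\ge p_i-\delta$ for all $v\in X$ and $i\le m$. Then
$$\log|X|+\sum_{i\le m}a_i\log|V|\le g_1\omega_1(V)+g_2\omega_2(V)
+\sum_{i\le m}\ \max_{\emptyset\ne W\subseteq V}\big(a_i\log|W|-g_i\omega_i(W)\big)+C.$$
\end{thm}

\begin{proof}
By continuity, for some $\delta>0$ the system remains feasible when each $p_i$ is
decreased by $2\delta$. Let $r$ be given by \cref{l:bookmain} for this new system.
The candidate with reservoir $X$ and all page sets equal to $V$ has $r$-potential
at least
$$\log|X|+\sum_ia_i\log|V|+mr\log\delta-g_1\omega_1(V)-g_2\omega_2(V).$$
On the other hand, a maximizing candidate $(X',Y_1',\dots,Y_m')$ has $|X'|<r$, so
its $r$-potential is at most $\log r+\sum_i(a_i\log|Y_i'|-g_i\omega_i(Y_i'))$.
\end{proof}

\section{Optimizing descent to a candidate}\label{s:opt}

For $\alpha,\beta>0$ let $\Delta_N(\alpha,\beta)$ be the maximum of
$$\log|V|-\beta\omega_1(V)-\alpha\omega_2(V)$$
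over all colorings with $|V|\le N$. Exchanging the colors shows that
$\Delta_N(\alpha,\beta)=\Delta_N(\beta,\alpha)$. If $\Delta_N(\alpha,\beta)$ is
bounded as $N\to\infty$, then $R(k,\ell)\le Ce^{\beta k+\alpha\ell}$ for some $C$
and all $k,\ell$.

The descent through neighborhoods is contained in the following remark. If $V$
attains $\Delta_N(\alpha,\beta)$, then
\begin{equation}\label{e:degrees}
d_1(v,V)\le e^{-\beta}\quad\text{and}\quad d_2(v,V)\le e^{-\alpha}
\qquad\text{for every }v\in V.
\end{equation}
Indeed, a non-empty $N_i(v)$ is a competing coloring, and
$\omega_i(N_i(v))\le\omega_i(V)-1$.

Our bounds will depend on each other, so we prove them simultaneously. Given a
finite set $\mc P$ of pairs $(\alpha,\beta)$, let $\Delta_N$ be the maximum of $0$
and of the numbers $\Delta_N(\alpha,\beta)$ with $(\alpha,\beta)\in\mc P$. We say
that $\mc P$ \emph{supports} a pair $(\alpha,\beta)$ if there are $0\le\rho<1$ and
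$C$ such that
$$\Delta_N(\alpha,\beta)\le\rho\Delta_N+C\qquad\text{for all }N.$$
If $\mc P$ supports each of its own elements, then $\Delta_N$ is bounded. To show
that a pair is supported, we may assume that the coloring attaining
$\Delta_N(\alpha,\beta)$ is larger than any given constant, because
$\Delta_N(\alpha,\beta)\le\log|V|$ for that coloring.

We use two page sets on the diagonal.

\begin{lem}\label{l:two}
Let $0<A<\log2$. Suppose that for every $p\in[1/2,e^{-A}]$ there are $a_1,a_2>0$
and $(\alpha_1,\beta_1),(\alpha_2,\beta_2)\in\mc P$ such that
\begin{equation}\label{e:linear}
\max\{a_1\alpha_1+a_2\beta_2,\ a_2\alpha_2+a_1\beta_1\}\le A(1+a_1+a_2)
\end{equation}
and
\begin{equation}\label{e:Lambda}
\Lambda(p):=\Big(\frac{e^{-\alpha_1}}{p}\Big)^{a_1}e^{a_2I(1-p,2/5)}
+\Big(\frac{e^{-\alpha_2}}{1-p}\Big)^{a_2}e^{a_1I(p,2/5)}<0.9 .
\end{equation}
Then $\mc P$ supports $(A,A)$.
\end{lem}

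\begin{proof}
For each $p$, the system with $m=2$, $\theta=2/5$, $(p_1,p_2)=(p,1-p)$ and
$g_i=a_i\alpha_i$ has $M_1+M_2=\Lambda(p)$, and so is feasible. Let $\delta_p$ be
given by \cref{t:book}. Fix finitely many intervals
$(p-\delta_p/2,p+\delta_p/2)$ that cover $[1/2,e^{-A}]$.

Let $V$ attain $\Delta_N(A,A)$, with $|V|$ large. By symmetry, assume that at
least half of the vertices have $d_1(v,V)\ge d_2(v,V)$. For these vertices
$1/2-1/|V|\le d_1(v,V)\le e^{-A}$ by \eqref{e:degrees}. Thus, for one of our
intervals, the set $X$ of vertices with $|d_1(v,V)-p|<\delta_p/2$ contains a
constant fraction of $V$. Every $v\in X$ also has $d_2(v,V)\ge1-p-\delta_p$.

For non-empty $W\subseteq V$ we have
$\log|W|-\alpha_i\omega_i(W)\le\beta_i\omega_{3-i}(V)+\Delta_N$. Hence
\cref{t:book} and \eqref{e:linear} give
$$(1+a_1+a_2)\big(\log|V|-A\omega_1(V)-A\omega_2(V)\big)\le(a_1+a_2)\Delta_N+C.$$
Only finitely many systems are involved, so the lemma follows.
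\end{proof}

For fixed $a_i$ and $\alpha_i$, the function $\Lambda$ is a sum of exponentials of
convex functions of $p$. It is therefore convex, and \eqref{e:Lambda} only needs
to be checked at the ends of an interval. This is already enough to
improve~\eqref{e:CFW}.

\begin{cor}\label{c:easy}
$R(k,k)\le C(25/4)^{2k/3}\le C\cdot3.394^k$ for an absolute constant $C$.
\end{cor}

\begin{proof}
Let $\mc P=\{(\log5,\log(5/4))\}$. The Erd\H{o}s--Szekeres bound gives
$|V|<\binom{\omega_1(V)+\omega_2(V)}{\omega_1(V)}\le(5/4)^{\omega_1(V)}5^{\omega_2(V)}$,
so $\Delta_N=0$. Apply \cref{l:two} with $a_1=a_2=1$ and $A=\frac13\log(25/4)$. We
have $e^{-A}<0.55$ and $\Lambda(0.45)=\Lambda(0.55)=0.877\ldots<0.9$.
\end{proof}

To do better we need to replace the Erd\H{o}s--Szekeres bound inside the page
sets. There the clique sizes are unbalanced, and one page set is enough.

\begin{lem}\label{l:one}
Let $0<x,\mu<1$, and let $(\alpha_*,\beta_*)\in\mc P$ satisfy
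$\beta_*+\log(1-x)>0$. Put
\begin{equation}\label{e:a}
a=\frac{\mu/3-\log(1-\mu)}{\beta_*+\log(1-x)},
\end{equation}
and let $\alpha',\beta'$ satisfy
\begin{equation}\label{e:primes}
\alpha'>\frac{\log(1/\mu)-(1-\mu)/4+aI(1-x,3/4)+a\alpha_*}{1+a},\qquad
\beta'\ge\frac{a\beta_*}{1+a}.
\end{equation}
Let $\alpha=\log(1/x)$. Suppose that, for some $0<\tau\le1$ and
$(\alpha^-,\beta^-)\in\mc P$,
\begin{equation}\label{e:convex}
\alpha\ge\tau\alpha'+(1-\tau)\alpha^-,\qquad\beta\ge\tau\beta'+(1-\tau)\beta^- .
\end{equation}
Then $\mc P$ supports $(\alpha,\beta)$.
\end{lem}

\begin{proof}
Consider the system with $m=1$, $\theta=3/4$, $a_1=a$, $p_1=1-x$, $g_1=a\beta_*$
and $g_2=(1+a)\alpha'-a\alpha_*$. It is feasible by \cref{o:feasible}(2). Let $V$
attain $\Delta_N(\alpha,\beta)$, with $|V|$ large. By \eqref{e:degrees}, every
vertex has $d_1(v,V)\ge1-x-1/|V|$, so \cref{t:book} applies with $X=V$. Since
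$\log|W|-\beta_*\omega_1(W)\le\alpha_*\omega_2(V)+\Delta_N$ for non-empty
$W\subseteq V$, we get
$$\log|V|\le\beta'\omega_1(V)+\alpha'\omega_2(V)+\frac a{1+a}\Delta_N+C .$$
We also have $\log|V|\le\beta^-\omega_1(V)+\alpha^-\omega_2(V)+\Delta_N$. Adding
these inequalities with weights $\tau$ and $1-\tau$ gives
$\Delta_N(\alpha,\beta)\le\big(1-\frac{\tau}{1+a}\big)\Delta_N+\tau C$.
\end{proof}

From now on $\mc P$ consists of $P_0=(0.578,0.578)$ and the eleven pairs
$P(x)=(\log(1/x),\beta(x))$ given by
$$
\begin{array}{c|cccccc}
x&0.10&0.12&0.14&0.16&0.18&0.20\\
\beta(x)&0.0803&0.0950&0.1110&0.1288&0.1467&0.1648\\[1mm]\hline
x&0.22&0.24&0.26&0.28&0.30\\
\beta(x)&0.1832&0.2023&0.2222&0.2432&0.2660
\end{array}
$$

\begin{lem}\label{l:numerics}
Each pair $P(x)$ satisfies the hypotheses of \cref{l:one}, and $A=0.578$ satisfies
the hypotheses of \cref{l:two}.
\end{lem}

The parameters that prove \cref{l:numerics} are listed in \cref{s:appendix}.

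\begin{proof}[Proof of \cref{t:main}]
By Lemmas~\ref{l:two}, \ref{l:one} and~\ref{l:numerics}, the set $\mc P$ supports
each of its elements. So $\Delta_N$ is bounded, and for some $C$ we have
\begin{equation}\label{e:allpairs}
R(k,\ell)\le Ce^{\beta k+\alpha\ell}\qquad
\text{for all }(\alpha,\beta)\in\mc P\text{ and all }k,\ell .
\end{equation}
The theorem is the case $(\alpha,\beta)=P_0$.
\end{proof}

\begin{proof}[Proof of \cref{c:range}]
Let $\lambda=\ell/k$. For $\lambda\le0.3$ we have
$G(\lambda)\le-0.2338e^{-0.3}\lambda\le-\lambda/6$, so \eqref{e:GNNW} suffices.
For the remaining range, put
$$h(\lambda)=(1+\lambda)\log(1+\lambda)-\lambda\log\lambda-\lambda/6 .$$
By Stirling's formula and \eqref{e:allpairs}, it is enough to find
$(\alpha,\beta)\in\mc P$ with $\beta+\alpha\lambda\le h(\lambda)$. The function
$h$ is concave, with $h(0.3)>0.652$, $h(0.5)>0.871$ and $h(1)>1.219$. Checking
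endpoints, we see that $P(0.30)$ works on $[0.3,0.5]$ and $P_0$ works on
$[0.5,1]$.
\end{proof}

\begin{rem}
We have not been able to prove $R(k,k)\le3^k$, and the gap to the lower bound
$2^{k/2}$ remains exponential. Finer tables should lower our base a little.
However, there is almost no room in \eqref{e:corrintro}. Let $t=0$, and let $s$
equal $1$ with probability $1/3$ and $-1/2$ otherwise. Then all mixed moments are
non-negative, while the left side of \eqref{e:corrintro} equals
$(e^{2/5}+2e^{-1/2})/3=0.9016\ldots$. A substantially larger constant would have
to use more about the kernels $K_i$ than the signs of their moments.
\end{rem}

\appendix
\section{Proof of \cref{l:numerics}}\label{s:appendix}

Every entry below is a single evaluation of an elementary expression.

For the pair $P(x)$ we use the values of $(\alpha_*,\beta_*)$, $\mu$, $\alpha'$
and $\beta'$ in the first table. The columns for $a$, defined by \eqref{e:a}, and
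for $I=I(1-x,3/4)$ are rounded and are included only for convenience. The entries
$\alpha'$ and $\beta'$ are the right sides of \eqref{e:primes}, rounded up.

In the first row we take $\tau=1$, and $\alpha'<\log10$. In every other row we
take
$$(\alpha^-,\beta^-)=P(x-0.02),\qquad
\tau=\frac{\alpha^--\log(1/x)}{\alpha^--\alpha'}\in(0,1),$$
so that the first inequality in \eqref{e:convex} is an equality. The last column
is an upper bound on $\tau\beta'+(1-\tau)\beta^-$. In each row it is less than
$\beta(x)$, which gives the second inequality.
$$
\begin{array}{cccccccc}
\toprule
x&(\alpha_*,\beta_*)&\mu&a&I&\alpha'&\beta'&\tau\beta'+(1-\tau)\beta^-\\
\midrule
0.10&P(0.30)&0.051&0.4317&0.04338&2.2891&0.08021&0.08021\\
0.12&P(0.30)&0.08&0.7965&0.05286&1.8352&0.11794&0.09499\\
0.14&P(0.30)&0.10&1.2042&0.06264&1.6346&0.14533&0.11098\\
0.16&P(0.30)&0.10&1.5134&0.07274&1.5954&0.16017&0.12872\\
0.18&P_0&0.14&0.5203&0.08317&1.3781&0.19782&0.14669\\
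0.20&P_0&0.16&0.6416&0.09394&1.2511&0.22592&0.16471\\
0.22&P_0&0.18&0.7843&0.10509&1.1465&0.25407&0.18318\\
0.24&P_0&0.20&0.9547&0.11663&1.0604&0.28231&0.20221\\
0.26&P_0&0.22&1.1622&0.12858&0.9899&0.31068&0.22215\\
0.28&P_0&0.24&1.4206&0.14098&0.9331&0.33922&0.24315\\
0.30&P_0&0.24&1.6014&0.15384&0.9261&0.35582&0.26561\\
\bottomrule
\end{array}
$$

For $A=0.578$ we have $e^{-A}<0.57$. We use one choice of parameters on each of
two intervals. The computed values in the second table are rounded to five
decimal places.
$$
\begin{array}{lcc}
\toprule
&p\in[0.5,0.525]&p\in[0.525,0.57]\\
\midrule
(\alpha_1,\beta_1),\ (\alpha_2,\beta_2)&P(0.28),\ P(0.26)&P(0.30),\ P(0.22)\\
a_1,\ a_2&1.565,\ 1.4327&1.661,\ 1.17\\
a_1\alpha_1+a_2\beta_2&2.31054&2.21414\\
a_2\alpha_2+a_1\beta_1&2.31056&2.21336\\
A(1+a_1+a_2)&2.31067&2.21432\\
\Lambda\text{ at the left end}&0.89976&0.89898\\
\Lambda\text{ at the right end}&0.89973&0.89710\\
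\bottomrule
\end{array}
$$
The values of $I(p,2/5)$ needed here, at $p=0.43$, $0.475$, $0.5$, $0.525$ and
$0.57$, are approximately $0.105224$, $0.089871$, $0.082283$, $0.075267$ and
$0.063882$. Thus \eqref{e:linear} holds on both intervals, and so does
\eqref{e:Lambda}, by the convexity of $\Lambda$. \qed

\end{document}
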